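\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{observation}[lemma]{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\track}{\textsc{Track}}
\newcommand{\lmin}{\ell_{\min}}
\newcommand{\lmax}{\ell_{\max}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\bend}{bend}
\DeclareMathOperator{\dist}{dist}

\title{Tight Bounds for Metrical Task Systems on the Line\\ and in Uniformly Convex Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the randomized competitive ratio of metrical task systems on $n$
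equally spaced points on the line is $\Theta(\log^{3/2} n)$. The upper bound
holds for every $n$-point tree metric and every $n$-point Euclidean metric,
whatever the dimension and the aspect ratio. It is the case $p=2$ of an
$O(\log^{2-1/p} n)$ bound for $p$-uniformly convex spaces, which is tight in
$\ell_p$ for every $p\ge 2$. The lower bound also refutes the randomized
$k$-server conjecture on the line.
\end{abstract}

\section{Introduction}

A metrical task system (MTS), in the sense of Borodin, Linial, and
Saks~\cite{BLS92}, is given by a metric space $M$ of $n$ states. Tasks arrive
one at a time, and each names a cost for every state. Having seen a task, the
algorithm may move. It pays the distance it travels plus the cost of the state
in which it lands.

The deterministic competitive ratio is $2n-1$ on every metric
space~\cite{BLS92}. The randomized ratio, which we denote by $\rho(M)$, depends
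on the space. It is $\Theta(\log n)$ on the uniform metric~\cite{BLS92}. The
usual route to a general upper bound is to embed $M$ at random into a
hierarchically well-separated tree (HST)~\cite{Bar96}, and there to combine
algorithms for subtrees by means of unfair task
systems~\cite{BKRS00,Sei99,BBBT97}. In this way Fiat and Mendel~\cite{FM03}
obtained $O(\log n\log\log n)$ on HSTs and $O((\log n\log\log n)^2)$ in general.
Bubeck, Cohen, Lee, and Lee~\cite{BCLL21} improved the first bound to
$O(\log n)$. With the embedding of Fakcharoenphol, Rao, and
Talwar~\cite{FRT04} this gives $\rho(M)=O(\log^2 n)$ for all $M$; see
also~\cite{CL22,EL22}. Bubeck, Coester, and Rabani~\cite{BCR23} then proved
that $\rho(M)=\Omega(\log n)$ for all $M$, and that $\rho(M)=\Omega(\log^2 n)$
for certain graphs resembling the diamond graphs.

The worst case over all metrics is thus settled, and a better bound has to use
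the geometry of $M$. Fiat and Mendel proved $O(\log^2 n)$ for equally spaced
points on the line, and they proposed this space as the first place to try to
break that bound. To our knowledge the line has remained between
$\Omega(\log n)$ and $O(\log^2 n)$. Nor was anything better than $O(\log^2 n)$
known for Euclidean metrics, or for trees of large depth. (On trees of depth
$D$ the ratio is $O(D\log n)$~\cite{BCLL21}.)

In this paper we show that neither of the two bounds is the truth. The
competitive ratio on $n$ equally spaced points on the line is
\[
\Theta(\log^{3/2} n).
\]
The upper bound holds for any $n$ points in any CAT(0) space, and so for all
tree metrics and all Euclidean metrics. More generally, we prove a bound of
$O(\log^{2-1/p} n)$ for any $n$ points in a space that is uniformly convex with
exponent $p\ge2$, and we give a matching lower bound in $\ell_p$. This
determines the worst competitive ratio of an $n$-point subset of $\ell_q$ for
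every $1<q<\infty$. At $q=\ln n$ it gives back the two $\log^2 n$ bounds
of~\cite{BCLL21,BCR23}.

Informally, the exponent arises as follows. An embedding into HSTs charges each
unit of offline movement in full at each of $\log n$ scales. But motion along a
geodesic at constant speed is predictable, and only bending ought to be
charged. If a path in Euclidean space bends by $\varepsilon_k$ at scale $k$,
then on average $\sum_k\varepsilon_k^2=O(1)$, and hence
$\sum_k\varepsilon_k=O(\sqrt{\log n})$. Estimates of this type are classical in
analysis~\cite{Dor85,Jon90}, and they underlie the notion of Markov
convexity~\cite{LNP09}.

The obstacle to using them is that a task sequence does not say what ``constant
speed'' means. Two algorithms that follow nearly the same path may be at
different stages of it, and then it is expensive to switch between them. We
therefore give every algorithm a \emph{clock} that measures its amortized cost,
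and we describe the offline path as a function of this clock. The proper
parametrization of the path then depends on its own description, and we obtain
it from a fixed point theorem. Passing the amortized cost of an algorithm up to
the algorithm that combines it with others is an idea of~\cite{FM03}. Our
combining rule is a form of exponential weights~\cite{BB00}, with shifted
weights and individual learning rates as in~\cite{BCLL21,CL22}. The dependence
on $n$ alone comes from a telescoping sum of volume ratios, as in~\cite{FRT04}.

Our lower bound builds on the race of~\cite{BCR23}, in which two copies of a
hard instance are advanced at random and the leading copy is killed. The graphs
used there are planar, so by Rao's embedding~\cite{Rao99} they already give
$\Omega(\log^{3/2}n)$ in Euclidean spaces of growing dimension. On the line
there is no room for disjoint copies. We let the two copies drift apart
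gradually. The offline player pays for the drifts of all the scales at once,
but they have independent signs and mostly cancel.

We also consider the \emph{$k$-server problem}. The conjecture that its
randomized competitive ratio is $\Theta(\log k)$ on every metric space was
refuted in~\cite{BCR23}, and an $O(\log^2 k)$ bound for all metric spaces was
recently announced~\cite{OAI26}. For the line the best lower bound we know of
is $\Omega(\log k)$~\cite{BCR23}. We raise it to $\Omega(\log^{3/2}k)$, which
is tight on $k+1$ equally spaced points.

\paragraph{Outline of the paper}
Section~\ref{sec:prelim} defines the spaces we work with and the algorithms
with clocks. Section~\ref{sec:combine} shows how to combine such algorithms.
Section~\ref{sec:upper} applies this recursively to prove the upper bound.
Section~\ref{sec:lower}, which is independent of the two sections before it,
proves the lower bound. The results stated above are derived in
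Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

A \emph{task} is a vector of non-negative reals indexed by $M$. The cost of a
solution is the sum of its \emph{service cost} and its \emph{movement cost}. A
randomized online algorithm is $R$-competitive if, on every task sequence fixed
in advance, its expected cost is at most $R$ times the optimal offline cost
plus a constant independent of the sequence. The infimum of such $R$ is
$\rho(M)$. Passing to a subspace cannot increase $\rho$, and a change of metric
of distortion $D$ changes $\rho$ by a factor of at most $D$. We write $B(y,r)$
for the closed ball and $B^\circ(y,r)$ for the open ball. Geodesics are always
parametrized at constant speed, possibly zero.

\begin{definition}\label{def:convex}
Let $p\ge2$ and $K\ge1$. A geodesic metric space $(Y,d)$ is
\emph{$(p,K)$-convex} if:
\begin{enumerate}
\item For any two geodesics $\alpha,\alpha'$ defined on the same interval, the
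function $u\mapsto d(\alpha(u),\alpha'(u))$ is convex. In particular, geodesics
are unique.
\item For all $x,y,z\in Y$, the midpoint $w$ of $x$ and $z$ satisfies
\begin{equation}\label{eq:convex}
d(y,w)^p\le K^p\Bigl(\tfrac12 d(x,y)^p+\tfrac12 d(y,z)^p-2^{-p}d(x,z)^p\Bigr).
\end{equation}
\end{enumerate}
\end{definition}

\begin{observation}\label{obs:examples}
CAT(0) spaces, which include Hilbert spaces and metric trees, are
$(2,1)$-convex \cite[Chapter~II]{BH99}. A normed space is $(p,K)$-convex if
\[
\|a\|^p+K^{-p}\|b\|^p\le\tfrac12\bigl(\|a+b\|^p+\|a-b\|^p\bigr)\quad\text{for all }a,b;
\]
take $a=(z-x)/2$ and $b=y-w$. In $\ell_q$ this inequality holds with
$(p,K)=(q,1)$ for $q\ge2$~\cite{Cla36}, and with $(p,K)=(2,(q-1)^{-1/2})$ for
$1<q\le2$~\cite{BCL94}.
\end{observation}

It is convenient to work in continuous time and in a compact metric space
$\Gamma\supseteq M$. A task whose largest entry is $\vartheta$ is spread over
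$\vartheta$ units of time. During this time the \emph{rate}
$c_t:\Gamma\to[0,1]$ equals the task divided by $\vartheta$ on $M$, and equals
$1$ outside $M$. Let $W$ be the earthmover distance between probability
distributions on $\Gamma$. A \emph{fractional algorithm} is an online rule that
produces a curve $\mu_t$ of distributions, locally Lipschitz with respect to
$W$. Its cost is the integral of
\[
\cost_t=|\dot\mu_t|+\int c_t\,d\mu_t ,
\]
where $|\dot\mu_t|$ is the speed of the curve. Statements about derivatives are
meant to hold for almost every $t$. The next lemma is standard
(cf.~\cite{BCLL21}).

\begin{lemma}\label{lem:round}
For every fractional algorithm on $\Gamma$ there is a randomized online
algorithm on $M$ whose expected cost is larger by at most $\diam\Gamma$.
\end{lemma}
\begin{proof}
When task $j$ arrives, simulate the fractional algorithm over the time interval
of the task. Pick a time $t_j$ in it at which $\int c_t\,d\mu_t$ is at most its
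average over the interval. Sample $y_j\sim\mu_{t_j}$, optimally coupled with
$y_{j-1}$. If $y_j\in M$, serve the task at $y_j$, and otherwise stay in place.
Staying does not increase the service cost, because $c_t$ is largest outside
$M$. By the triangle inequality it does not increase the movement cost. The
first move costs at most $\diam\Gamma$.
\end{proof}

\begin{definition}
A \emph{runner} on an interval $[u,u']$ with \emph{price} $\lambda$ is a
fractional algorithm that can be started at any time, and that maintains online
a non-decreasing, locally Lipschitz \emph{clock} $\tau_t$ such that
$\cost_t\le\lambda\dot\tau_t$. The clock starts at $u$, and the runner
\emph{stops} when the clock reaches $u'$. We allow $u'=\infty$. The initial
distribution, and the distribution at the time of stopping, may not depend on
the input.
\end{definition}

\begin{observation}\label{obs:runners}
\begin{enumerate}
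\item A \emph{walk} traverses a $1$-Lipschitz curve of distributions with
$\dot\tau_t=1$. It has price~$2$. Linear interpolation gives a walk from $\mu$
to $\mu'$ of any length at least $W(\mu,\mu')$.
\item A \emph{wait} at $x$ stays at the point $x$ with $\dot\tau_t=c_t(x)/2$.
It has price $2$.
\item If a runner ends in the distribution in which another starts, they can be
concatenated. The price is the larger of the two prices.
\item Dividing the clock by a constant multiplies the price by that constant.
\end{enumerate}
\end{observation}

\section{A Combining Theorem for Runners}\label{sec:combine}

Suppose that several runners stay near the same curve $\gamma$, each according
to its own clock. We want a single runner that outlasts all of them. It should
follow, roughly, the one whose clock is furthest behind. Then it only switches
between runners whose clocks are close, and these are close in space. One
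runner, $\A_0$, plays a special role: the surcharge on its price is small when
the other runners have small weights $\pi_i$.

\begin{theorem}\label{thm:combine}
Let $r,\ell>0$, $\lambda\in[2,3]$, and $\gamma:[0,\ell]\to\Gamma$. Let
$\A_0,\dots,\A_b$ be runners on $[0,\infty)$, with clocks $\theta_i$ and prices
$\lambda_i>0$. Given $\pi_i,\beta_i>0$ for $1\le i\le b$, put
$h_i=\beta_i^{-1}\ln(1+1/\pi_i)$, and put $\beta_0=h_0=0$. Assume that
\begin{itemize}
\item[(a)] whenever $u\in[0,\ell]$ and $u-h_i\le\theta_i\le u$, the
distribution of $\A_i$ is supported in $B(\gamma(u),5r)$;
\item[(b)] whenever $\theta_0=\ell$, the distribution of $\A_0$ is a fixed
distribution $\mu'$, supported in $B(\gamma(\ell),5r)$;
\item[(c)] $\lambda_i+60r\beta_i+60r\sum_{j\ge1}\pi_j\beta_j\le\lambda$ for
$0\le i\le b$.
\end{itemize}
Then there is a runner $\A$ on $[0,\ell]$ with price $\lambda$, which starts in
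the initial distribution of $\A_0$ and ends in $\mu'$, such that:
\begin{enumerate}
\item If all the runners are started together, then $\A$ does not stop before
$\theta_i\ge\ell-h_i$ for all $i$.
\item When the clock of $\A$ is $\tau$, its distribution is supported in
$B(\gamma(u),5r)$ for some $u\in[0,\ell]$ with
$0\le u-\tau\le 15r+\max_{i\ge1}\beta_i^{-1}$. (An empty maximum is $0$.)
\end{enumerate}
\end{theorem}

\subsection{The Construction of the Combined Runner}

For $i\ge1$ let $f_i(x)=\pi_i(e^{\beta_ix}-1)$ when $x\ge0$, and $f_i(x)=0$
when $x<0$. Thus $f_i(h_i)=1$. Define the following functions of the clocks:
\begin{gather*}
z=\max\Bigl\{u\le\theta_0:\ \sum_{i\ge1}f_i(u-\theta_i)\le1\Bigr\},\qquad
q_i=f_i(z-\theta_i)\quad(i\ge1),\qquad q_0=1-\sum_{i\ge1}q_i,\\
F_i=\int_0^{z-\theta_i}f_i(x)\,dx\quad(i\ge1),\qquad
\Phi=\sum_{i\ge1}(\lambda_iF_i+30r\,q_i).
\end{gather*}

\medskip\noindent\textsc{Algorithm $\A$.} Simulate $\A_0,\dots,\A_b$.
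\begin{enumerate}
\item Until $z$ reaches $\ell$, hold the mixture of their distributions with
weights $q_0,\dots,q_b$. The clock is $\tau=z-\Phi/\lambda$.
\item When $z$ reaches $\ell$, use the remaining $\Phi/\lambda$ units of the
clock to walk to $\mu'$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:combine}}

The value $z$ is non-decreasing in each $\theta_i$, and adding a constant to
all the $\theta_i$ adds the same constant to $z$. So $z$ is non-decreasing and
locally Lipschitz in time. Initially $z=0$, $q_0=1$, and $\Phi=0$. From the
definition of $z$,
\begin{equation}\label{eq:lag}
z-\theta_i\le h_i\ \text{ for all }i\ge0,\qquad\text{and}\qquad
q_i>0\ \Longrightarrow\ \theta_i\le z .
\end{equation}
In particular, $\theta_0=z$ when $q_0>0$. By (a), the runners with positive
weight are all supported in $B(\gamma(z),5r)$.

Consider the first stage. The cost of a mixture is at most the weighted cost of
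its components plus the cost of changing the weights. The weights move mass at
rate $\frac12\sum_{i\ge0}|\dot q_i|\le\sum_{i\ge1}|\dot q_i|$. Since
$\dot q_i=0$ where $q_i=0$, this mass moves a distance of at most $10r$. Hence
\[
\cost_t\le\sum_{i\ge0}\lambda_iq_i\dot\theta_i+30r\sum_{i\ge1}|\dot q_i|.
\]
We have $q_0\dot\theta_0=q_0\dot z$, and for $i\ge1$,
\[
q_i\dot\theta_i=q_i\dot z-\dot F_i,\qquad
|\dot q_i|=2\max\{\dot q_i,0\}-\dot q_i\le2\beta_i(q_i+\pi_i)\dot z-\dot q_i .
\]
Substituting, and using (c), we get
\[
\cost_t\le\Bigl(\sum_{i\ge0}q_i(\lambda_i+60r\beta_i)+60r\sum_{j\ge1}\pi_j\beta_j\Bigr)\dot z-\dot\Phi
\le\lambda\dot z-\dot\Phi=\lambda\dot\tau .
\]
This also shows that $\tau$ is non-decreasing.

When the second stage begins, the part of the mixture that belongs to $\A_0$ is
already $q_0\mu'$, by (b). The distance to $\mu'$ is therefore at most
$10r(1-q_0)\le\Phi/\lambda$, so the walk exists. Its price is $2\le\lambda$,
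and it stays in $B(\gamma(\ell),5r)$.

Since $\tau\le z$, the runner does not stop before $z=\ell$, and the first
claim follows from~\eqref{eq:lag}. For the second claim take $u=z$ in the first
stage and $u=\ell$ in the second. As $0\le F_i\le q_i/\beta_i$, we have
$0\le\Phi/\lambda\le\max_{i\ge1}\beta_i^{-1}+15r$. \qed

\section{Uniformly Convex Spaces}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $M$ be a set of $n\ge2$ points in a $(p,K)$-convex space. There is a
randomized online algorithm for the MTS on $M$ with the following guarantee. If
a task sequence has an offline solution with service cost $S^*$ and movement
cost $D^*$, then the expected cost of the algorithm is at most
\[
6S^*+O\bigl(K(\ln n)^{2-1/p}\bigr)D^*+c .
\]
The constant in the $O(\cdot)$ is absolute, and $c$ does not depend on the task
sequence.
\end{theorem}

Throughout this section $H=3000$, $A$ is a sufficiently large absolute
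constant, and
\[
L=A\ln n,\qquad C=AKL^{2-1/p}\ge AL^{3/2}.
\]
In Section~\ref{sec:curves} we measure how hard it is to describe a curve at a
given scale. In Section~\ref{sec:track} we build a runner that pays for such a
description at every scale by lowering its price. Section~\ref{sec:proofupper}
shows that an offline solution can be parametrized so that the price suffices.

\subsection{Curves and Their Complexity}\label{sec:curves}

Let $\Gamma$ be the union of the geodesics between points of $M$. Let $\nu$ be
the measure on $\Gamma$ that has a unit atom at each point of $M$, plus a unit
of mass spread uniformly along each of the $\binom n2$ geodesics. Then
$\nu(\Gamma)\le n^2$. For $y\in\Gamma$ and $r>0$, the \emph{anchor} $\nu_{y,r}$
is $\nu$ conditioned on $B(y,2r)$, and the \emph{growth} at $y$ is
\[
g_r(y)=\ln\frac{\nu(B^\circ(y,4r))}{\nu(B(y,r/16))}.
\]
The function $g_r$ is non-negative, bounded, and lower semicontinuous on
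$\Gamma$.

Fix powers of two $\lmin<\lmax$ such that $\lmin$ is at most the smallest
distance in $M$ and $\lmax\ge L^2\diam\Gamma$. A \emph{window} is a closed
dyadic interval $I\subset\R$ with $\lmin\le|I|\le\lmax$. Its \emph{radius} is
$r=|I|/L^2$. Windows of length $\lmin$ are \emph{bottom} windows, and those of
length $\lmax$ are \emph{top} windows. We write $2I$ and $3I$ for the
concentric intervals two and three times as long as $I$. If $I_1,I_2$ are the
halves of $I$, then $3I_1\cup3I_2=2I$.

A \emph{curve} is a $(1/C)$-Lipschitz map $X:\R\to\Gamma$. Under uniform
convergence on bounded intervals the curves form a compact space. Two curves
are \emph{$r$-close} on an interval if their distance is at most $r$ at each of
its points. The \emph{chord} of $X$ on an interval $Q$ is the geodesic on $Q$
that agrees with $X$ at both ends. Let $\dev_X(Q)$ be the largest distance on
$Q$ between $X$ and its chord. Clearly $\dev_X(Q)\le|Q|/C$.

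Let $\Q$ consist of all dyadic intervals of length at most $\lmax$, and of
their translates by $\lmax/3$. For $2^j\le\lmax$, the endpoints of the two
kinds of intervals of length $2^j$ are at least $2^j/3$ apart. So every
interval of length $2^j/4$ lies in a member of $\Q$ of length $2^j$.

\begin{definition}
The \emph{complexity} of a curve $X$ on a window $I$ of radius $r$ is
$a_I(X)=G_I(X)+R_I(X)$, where
\begin{align*}
G_I(X)&=\frac1{|I|}\int_{3I}g_r(X(u))\,du,\\
R_I(X)&=\max\bigl\{|I|/|Q|:\ Q\in\Q,\ |Q|\le|I|,\ Q\cap3I\ne\emptyset,\ \dev_X(Q)>r/16\bigr\}.
\end{align*}
If there is no such $Q$, then $R_I(X)=0$.
\end{definition}

Thus $R_I(X)$ is zero or one of $1,2,4,\dots$, and $R_I(X)\le16L^2/C$. Both
terms are lower semicontinuous in $X$: the first by Fatou's lemma, and the
second because $\dev_X(Q)$ is continuous in $X$.

The next lemma says that there are few essentially different curves of low
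complexity.

\begin{lemma}\label{lem:net}
Let $I$ be a window of radius $r$ and let $\gamma$ be a curve. There are curves
$\gamma_0,\dots,\gamma_b$, all $r$-close to $\gamma$ on $3I$, with the
following properties. Write $a_i=a_I(\gamma_i)$ and
$m_i=\max\{1,2R_I(\gamma_i)\}$.
\begin{enumerate}
\item Every curve $X$ that is $r$-close to $\gamma$ on $3I$ is $(r/2)$-close on
$2I$ to some $\gamma_i$ with $a_i\le a_I(X)$.
\item $a_0\le a_1\le\dots\le a_b$, and $a_i\ge1/12$ for $i\ge1$.
\item $\sum_{i\ge1}a_ie^{-16m_ia_i}\le16a_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the curves greedily. The candidates for $\gamma_i$ are the curves that
are $r$-close to $\gamma$ on $3I$ and whose uniform distance on $2I$ from each
earlier $\gamma_j$ is at least $r/2$. Take a candidate of least complexity. By
compactness and semicontinuity the minimum is attained and the process ends.
The $a_i$ are non-decreasing. For the first property, take the first $\gamma_i$
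at uniform distance less than $r/2$ from $X$ on $2I$. Then $X$ was a candidate
when $\gamma_i$ was chosen.

We claim that for every $m\in\{1,2,4,\dots\}$,
\begin{equation}\label{eq:kraft}
\sum_{i:\,R_I(\gamma_i)<m}e^{-8ma_i}\le1 .
\end{equation}
Cut $3I$ into $24m$ equal parts $P_1,\dots,P_{24m}$, from left to right.
Independently for each $j$, pick $u_j$ uniformly in $P_j$ and then pick
$y_j\sim\nu_{\gamma(u_j),r}$. Say that $\gamma_i$ is \emph{hit} if
$d(\gamma_i(u_j),y_j)\le r/16$ for all $j$. For $u\in3I$,
\[
B(\gamma_i(u),r/16)\subseteq B(\gamma(u),2r)\subseteq B^\circ(\gamma_i(u),4r).
\]
So, by Jensen's inequality, $\gamma_i$ is hit with probability at least
\[
\prod_j\frac1{|P_j|}\int_{P_j}e^{-g_r(\gamma_i(u))}\,du\ \ge\ e^{-8mG_I(\gamma_i)}\ \ge\ e^{-8ma_i}.
\]
Suppose that two curves with $R_I<m$ are both hit. The interval
$P_j\cup P_{j+1}$ lies in some $Q\in\Q$ of length $|I|/m$. On $Q$ each of the
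two curves is within $r/16$ of its chord. The two chords are within $4r/16$ of
each other at $u_j$ and at $u_{j+1}$, and by convexity also in between. Hence
the curves are $(6r/16)$-close on $[u_1,u_{24m}]\supseteq2I$. This is
impossible for distinct members of the list. The events are therefore disjoint,
which proves~\eqref{eq:kraft}.

If $a_1<1$, then $R_I(\gamma_0)=R_I(\gamma_1)=0$. Now~\eqref{eq:kraft} with
$m=1$ gives $2e^{-8a_1}\le1$, so $a_1\ge1/12$.

For the last property, fix $m$. Since $R_I(\gamma_i)<m_i$, we have
\[
\sum_{i\ge1:\,m_i=m}e^{-8ma_i}\le8ma_0 .
\]
Indeed, if $a_0\ge1$ this is immediate from~\eqref{eq:kraft}. If $a_0<1$, then
$\gamma_0$ takes part in~\eqref{eq:kraft}, and the sum is at most
$1-e^{-8ma_0}$. Also $a_ie^{-8ma_i}\le e^{-7ma_i}\le e^{-7m/12}$ for $i\ge1$.
The sum in the lemma is thus at most
$8a_0\sum_{m=1,2,4,\dots}me^{-7m/12}\le16a_0$.
\end{proof}

\begin{lemma}\label{lem:anchor}
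In the setting of Lemma~\ref{lem:net}, let $u$ be an endpoint of $I$. Then
$\nu_{\gamma_i(u),r/2}$ is supported in $B(\gamma(u),2r)$, and
\[
W(\nu_{\gamma(u),r},\nu_{\gamma_i(u),r/2})\le w_i:=\min\{4r,\,2Lra_i\}.
\]
\end{lemma}
\begin{proof}
Let $|u'-u|\le Lr$ and $y=\gamma_i(u')$. Then $d(y,\gamma_i(u))\le r/2$, so
\[
B(y,r/16)\subseteq B(\gamma_i(u),r)\subseteq B(\gamma(u),2r)\subseteq B^\circ(y,4r).
\]
The total variation distance between the two anchors is therefore at most
$1-e^{-g_r(y)}\le g_r(y)$. Averaging over $u'$, it is at most
$|I|a_i/(2Lr)=La_i/2$. Both anchors lie in a set of diameter at most $4r$.
\end{proof}

\subsection{The Construction of the Algorithm}\label{sec:track}

For every window $I=[u,u']$, curve $\gamma$, and $\lambda\in[2,3]$ we define a
runner $\track(I,\gamma,\lambda)$ on $I$. Let $r$ be the radius of $I$ and
$\ell=|I|$. The runner will start in $\nu_{\gamma(u),r}$ and end in
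$\nu_{\gamma(u'),r}$.

One way to do so is to \emph{skip} the window. This is the walk that holds the
point $\gamma(\tau)$ at clock $\tau$, except in the first and last $Lr$ units
of the clock. There it interpolates linearly between $\gamma(\tau)$ and the
respective anchor. Its speed is at most $3/L+1/C\le1$, and it stays in
$B(\gamma(\tau),3r)$.

\medskip\noindent\textsc{Algorithm $\track(I,\gamma,\lambda)$.}
Suppose first that $I$ is a bottom window. At most one $x\in M$ satisfies
$\gamma(I)\subseteq B(x,r)$. If there is none, skip. Otherwise walk to $x$ in
the first quarter of $I$, wait at $x$ in the middle half, and walk to the final
anchor in the last quarter.

Now suppose that $I$ has halves $I_1,I_2$ that are windows. Take the list of
Lemma~\ref{lem:net}, let
\[
\lambda_i'=\lambda-Ha_i/L,
\]
and discard the indices with $\lambda_i'<2$. If none is left, skip. Otherwise
the index $0$ is left. For the remaining $i\ge1$ put
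\[
\pi_i=e^{-16m_ia_i},\qquad\beta_i=\frac{a_i}{Lr},
\]
and define $h_i$ as in Theorem~\ref{thm:combine}. For each remaining $i\ge0$
form the concatenation of
\begin{enumerate}
\item a walk of length $w_i$ from $\nu_{\gamma(u),r}$ to $\nu_{\gamma_i(u),r/2}$;
\item $\track(I_1,\gamma_i,\lambda_i')$, followed by $\track(I_2,\gamma_i,\lambda_i')$;
\item a walk of length $w_i$ from $\nu_{\gamma_i(u'),r/2}$ to $\nu_{\gamma(u'),r}$.
\end{enumerate}
Rescale its clock linearly so that it runs through $[0,\ell-h_i]$. After that,
let it stay in its last distribution forever, with the clock advancing at rate
$1$. Call the result $\A_i$. Combine the $\A_i$ by Theorem~\ref{thm:combine},
identifying $I$ with $[0,\ell]$.

\begin{lemma}\label{lem:track}
$\track(I,\gamma,\lambda)$ is a well-defined runner with price $\lambda$. It
starts in $\nu_{\gamma(u),r}$ and ends in $\nu_{\gamma(u'),r}$. At clock $\tau$
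it is supported in $B(\gamma(\tau),6r)$.
\end{lemma}
\begin{proof}
We use induction on $|I|$. The claim is clear for a skip and for a bottom
window. In the remaining case the walks exist by Lemma~\ref{lem:anchor}, and we
check the assumptions of Theorem~\ref{thm:combine}.

For $i\ge1$ we have $a_i\ge1/12$, so
$h_i\le Lr(16m_i+(\ln2)/a_i)\le25m_iLr$. Moreover, $m_i\le12a_i$ and
$m_i\le1+32L^2/C$. Using $Ha_i\le L$ and $C\ge AL^{3/2}$, we obtain
\begin{equation}\label{eq:h}
h_i\le300a_iLr\le\ell/2,\qquad h_i\le25\,(L+32L^3/C)\,r\le Cr/4 .
\end{equation}
These bounds hold trivially for $h_0=0$.

Assumption (b) holds with $\mu'=\nu_{\gamma(u'),r}$. For (a), suppose that
$\theta_i\le\ell$. Then $\A_i$ is supported in $B(\gamma(v),4r)$ for some
$v\in[0,\ell]$ with $|v-\theta_i|\le h_i+2w_i$. Indeed, inside a recursive call
let $v$ be the clock of that call. By induction the support is within $3r$ of
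$\gamma_i(v)$. At other times let $v$ be the appropriate endpoint, and use
Lemma~\ref{lem:anchor}. Since $2h_i+2w_i\le Cr$ and $\gamma$ is
$(1/C)$-Lipschitz, (a) follows.

By~\eqref{eq:h}, the price of $\A_i$ is
\[
\lambda_i=\lambda_i'\,\frac{\ell+2w_i}{\ell-h_i}\le\lambda_i'+\frac{6(2w_i+h_i)}{\ell}\le\lambda_i'+\frac{1824\,a_i}{L}.
\]
Also $60r\beta_i\le60a_i/L$, and by Lemma~\ref{lem:net},
$60r\sum_j\pi_j\beta_j\le960a_0/L\le960a_i/L$. As $1824+60+960\le H$,
assumption (c) holds.

Finally, $15r+\max_{i\ge1}\beta_i^{-1}\le15r+12Lr\le Cr$. So the second claim of
Theorem~\ref{thm:combine} places the support in $B(\gamma(\tau),6r)$.
\end{proof}

Let $x_0$ be the initial state, regarded as a constant curve. Our fractional
algorithm is the concatenation of $\track(I,x_0,3)$ over the top windows $I$ in
$[0,\infty)$. All their anchors equal $\nu/\nu(\Gamma)$. The algorithm has
price $3$, so it remains to bound its clock at the end of the input.

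\subsection{Proof of Theorem~\ref{thm:upper}}\label{sec:proofupper}

For a curve $X$ and a window $I$ let
\[
\omega_X(I)=\frac HL\sum_{I'\supsetneq I}a_{I'}(X),
\]
the sum being over windows. A bottom window $I$ is \emph{good} for $X$ if
$\omega_X(I)\le1$ and $X$ is constant on $I$ with a value in $M$. A
\emph{timetable} for $X$ is a non-decreasing map $\phi$ from the multiples of
$\lmin$ to times, such that every bottom window $I=[u,u']$ with
$\phi(u)<\phi(u')$ is good and satisfies
\begin{equation}\label{eq:timetable}
\int_{\phi(u)}^{\phi(u')}c_t(X(u))\,dt<\lmin .
\end{equation}
The algorithm never gets ahead of a timetable.

\begin{lemma}\label{lem:behind}
Let $\phi$ be a timetable for $X$, and let $I=[u,u']$ be a window of radius
$r$. Suppose that $\gamma$ is $r$-close to $X$ on $3I$, and that
$\lambda\in[2,3]$ satisfies $\lambda\ge3-\omega_X(I)$. If
$\track(I,\gamma,\lambda)$ is started no earlier than $\phi(u)$, then it stops
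no earlier than $\phi(u')$.
\end{lemma}
\begin{proof}
We use induction on $|I|$. We may assume that $\phi(u)<\phi(u')$, so that $I$
contains a good bottom window. If $I$ itself is a bottom window, the runner
waits at $X(u)$ until a cost of $\lmin$ has accumulated there.
By~\eqref{eq:timetable} this does not happen before $\phi(u')$.

Otherwise, by Lemma~\ref{lem:net} some $\gamma_i$ with $a_i\le a_I(X)$ is
$(r/2)$-close to $X$ on $3I_1$ and on $3I_2$. We have
\[
\lambda_i'\ge3-\omega_X(I)-Ha_I(X)/L=3-\omega_X(I_1)=3-\omega_X(I_2)\ge2,
\]
where the last step holds because $I$ contains a good window. So the index $i$
is not discarded. Applying the induction hypothesis twice, we see that the
second recursive call in $\A_i$ stops no earlier than $\phi(u')$. By
Theorem~\ref{thm:combine}, the combined runner does not stop before that call
does.
\end{proof}

Now fix an offline solution. It visits states $x_0,\dots,x_N$, consecutive ones
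distinct, and pays service cost $s_j$ during the $j$th visit. Thus
$\sum_js_j=S^*$ and $N\lmin\le D^*$. Let
\[
T'=2S^*+CD^*+5\lmax,\qquad T=T'+CD^*.
\]
For $\zeta=(\zeta_0,\dots,\zeta_N)$ with $\zeta_j\ge0$ and $\sum_j\zeta_j=T'$,
define a curve $X_\zeta$ as follows. Starting at parameter $0$, it rests at
$x_0$ on an interval of length $\zeta_0$, travels to $x_1$ along the geodesic at
speed $1/C$, rests there on an interval of length $\zeta_1$, and so on. Outside
$[0,T]$ it is constant. The \emph{rests} are closed intervals, possibly single
points, and $\Theta$ denotes their union. In the next two lemmas $\zeta$ is
arbitrary and $X=X_\zeta$.

The first lemma is the only place where~\eqref{eq:convex} is used. It is a
version of the estimates of~\cite{Dor85,Jon90}.

\begin{lemma}\label{lem:bend}
$\sum_{Q\in\Q}\dev_X(Q)^p\,|Q|^{1-p}\le2(2K/C)^pT$.
\end{lemma}
\begin{proof}
The set $\Q$ is the union of two nested families, and we bound each by
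$(2K/C)^pT$. For a function $f\ge0$ on one of the families write
$\|f\|^p=\sum_Qf(Q)^p|Q|^{1-p}$. Only the intervals that contain one of the
finitely many breakpoints of $X$ contribute to $\|\dev_X\|$, so it is finite.

For $Q=[v,v']$ with halves $Q_1,Q_2$, let $\bend(Q)$ be the distance between
$X$ and its chord at the middle of $Q$, and let
$e(Q)=d(X(v),X(v'))^p|Q|^{1-p}$. Inequality~\eqref{eq:convex} says that
\[
\bend(Q)^p|Q|^{1-p}\le(K/2)^p\bigl(e(Q_1)+e(Q_2)-e(Q)\bigr).
\]
The right-hand sides telescope. Since $e(Q)\le|Q\cap[0,T]|/C^p$, we get
$\|\bend\|^p\le(K/2)^pT/C^p$.

By convexity, on $Q_i$ the chords of $Q$ and of $Q_i$ are within $\bend(Q)$ of
each other. Hence $\dev_X(Q)\le\bend(Q)+\max_i\dev_X(Q_i)$, and Minkowski's
inequality gives
\[
\|\dev_X\|\le\|\bend\|+2^{(1-p)/p}\|\dev_X\|\le\|\bend\|+\tfrac34\|\dev_X\| .
\]
So $\|\dev_X\|\le4\|\bend\|$.
\end{proof}

\begin{lemma}\label{lem:average}
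$\displaystyle\frac HL\sum_{I\cap\Theta\ne\emptyset}|I|\,a_I(X)\le\frac T4$,
where the sum is over windows.
\end{lemma}
\begin{proof}
We first bound the terms $R_I$. Given $Q$ and a radius $r$, at most five
windows $I$ of that radius have $|I|\ge|Q|$ and $3I\cap Q\neq\emptyset$. If $Q$
attains the maximum in $R_I(X)$, then $r<16\dev_X(Q)$ and, as $p\ge2$,
\[
|I|\,R_I(X)\le|I|\,(|I|/|Q|)^{p-1}=L^{2p}r^p|Q|^{1-p}.
\]
Sum the geometric series in $r$, and use Lemma~\ref{lem:bend} and
$C^p=(AK)^pL^{2p-1}$. This gives
\begin{equation}\label{eq:Rsum}
\sum_I|I|\,R_I(X)\le10\cdot16^pL^{2p}\sum_{Q\in\Q}\dev_X(Q)^p|Q|^{1-p}\le20\,(32/A)^pLT .
\end{equation}

We turn to the terms $G_I$. Almost every $u$ lies in $3I$ for three windows $I$
of each radius $r$. If one of them meets $\Theta$, then
$r\ge r(u):=\dist(u,\Theta)/(2L^2)$. Therefore
\[
\sum_{I\cap\Theta\ne\emptyset}|I|\,G_I(X)\le3\int_{-2\lmax}^{T+2\lmax}\sum_{r\ge r(u)}g_r(X(u))\,du ,
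\]
where $r$ ranges over the radii of windows. The two balls in the definition of
$g_r$ have radii in ratio $2^6$, so the inner sum telescopes. It is at most
\[
6\ln\frac{n^2}{\nu\bigl(B(X(u),r(u)/16)\bigr)} .
\]
If $X(u)\in M$, this is at most $12\ln n$. Otherwise $X$ is travelling along a
geodesic of some length $\Delta$, and $\dist(u,\Theta)=\vartheta C\Delta$ with
$0<\vartheta\le1/2$. Then $r(u)\ge\vartheta\Delta/(2L)$, and this geodesic alone
gives the ball a mass of at least $\vartheta/(32L)$. The average of
$\ln(1/\vartheta)$ over the trip is $1+\ln2$. Since $T\ge5\lmax$, we conclude
that
\begin{equation}\label{eq:Gsum}
\sum_{I\cap\Theta\ne\emptyset}|I|\,G_I(X)=O\bigl(T\ln(nL)\bigr)=O\Bigl(\frac{\ln A}{A}\Bigr)LT .
\end{equation}
For large $A$, each of~\eqref{eq:Rsum} and~\eqref{eq:Gsum} is at most
$LT/(8H)$.
\end{proof}

So for every $\zeta$ there are enough good windows in total. We need every
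visit to get its share. For this we use the lemma of Knaster, Kuratowski, and
Mazurkiewicz~\cite{KKM29}: closed subsets $Z_0,\dots,Z_N$ of an $N$-dimensional
simplex have a common point if, for every set $J$ of indices, the face spanned
by the vertices in $J$ is covered by $\bigcup_{j\in J}Z_j$.

\begin{lemma}\label{lem:kkm}
There is a $\zeta$ such that, for every $j$, the $j$th rest of $X_\zeta$
contains good windows of total length at least $s_j+\lmin$.
\end{lemma}
\begin{proof}
Let $Z_j$ be the set of $\zeta$ for which the $j$th rest has this property. The
curve $X_\zeta$ and the endpoints of its rests are continuous in $\zeta$, and
$\omega_X(I)$ is lower semicontinuous in $X$. So for each of the finitely many
bottom windows in $[0,T]$, lying in the $j$th rest and being good is a closed
condition on $\zeta$. Hence $Z_j$ is closed.

Fix $\zeta$. The bottom windows contained in rests have total length at least
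$T'-2(N+1)\lmin$. By Lemma~\ref{lem:average}, the sum of $|I|\,\omega_X(I)$
over these windows is at most $T/4$. The good ones among them therefore have
total length at least
\[
T'-\frac T4-2(N+1)\lmin=\frac32S^*+\frac12CD^*+\frac{15}4\lmax-2(N+1)\lmin\ \ge\ \sum_j(s_j+\lmin).
\]
Thus $\zeta\in Z_j$ for some $j$, and for this $j$ necessarily $\zeta_j>0$.
This is the covering condition of the lemma of~\cite{KKM29}.
\end{proof}

\emph{Proof of Theorem~\ref{thm:upper}.} Take $\zeta$ from
Lemma~\ref{lem:kkm}. Divide the time interval of the $j$th visit into
consecutive parts of equal service cost, one part for each good window in the
$j$th rest. Each part costs less than $\lmin$. Assign the parts to these windows
in order, and assign no time to the other bottom windows. This defines a
timetable $\phi$ for $X_\zeta$, with $\phi(0)=0$ and with $\phi(u)$ equal to the
end of the input for all $u\ge T$.

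A top window has radius at least $\diam\Gamma$, so Lemma~\ref{lem:behind}
applies to each $\track(I,x_0,3)$ in turn. Hence at the end of the input the
clock of our algorithm is at most $T+\lmax$. Its cost is at most
$3(T+\lmax)=6S^*+6CD^*+18\lmax$. Lemma~\ref{lem:round} completes the proof.
\qed

\section{A Lower Bound}\label{sec:lower}

In this section $L$ denotes a sufficiently large integer.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item The integers between $-2^L$ and $2^L$ have competitive ratio
$\Omega(L^{3/2})$.
\item For every $p\ge2$, some set of at most $4^L$ points in $\ell_p$ has
competitive ratio $\Omega(L^{2-1/p})$.
\end{enumerate}
The implied constants are absolute.
\end{theorem}

We prove both parts together, using unit vectors $e_1,\dots,e_L$. In the first
part they are all equal to $1\in\R$. In the second they are standard basis
vectors of $\ell_p$. Let $k_0=\lceil L^{3/4}\rceil$, $V=L^{2/3}$, and
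$\varepsilon=2^{-25}$. For $0\le k\le L$ let
\[
r_k=\varepsilon\max\{k,k_0\}^8/L^6,\qquad B_k=r_k2^k .
\]
Then $r_{k_0}\le1$, $r_L=\varepsilon L^2$, and $r_k\le\varepsilon k^2$ for
$k\ge k_0$. We construct a random task sequence on which every online algorithm
pays at least $B_L$ in expectation.

\subsection{The Construction of the Task Sequence}

\paragraph{Blocks}
A \emph{block} of \emph{order} $k$ has a dyadic interval of length $2^k$ and a
\emph{velocity} $v$. The root block has the interval $[0,2^L]$ and velocity
$0$. A block is \emph{plain} if $k\le k_0$ or $\|v\|>V$. A plain block consists
of $2^k$ \emph{leaves}, one for each unit interval $[s,s+1]$ in it. We call $s$
the \emph{height} of the leaf.

A block $F$ that is not plain is a \emph{fork}. Let $\Lambda_F(s)$ be the
distance from $s$ to the nearer end of its interval. We cut the interval into
\emph{pieces}. Measuring from the left end, $[0,4]$ is cut into unit pieces,
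and $[2^j,2^{j+1}]$ is cut into two equal pieces for $2\le j\le k-2$. The right
half is cut symmetrically. Each piece $Q$ has order at most $k-3$, and
\begin{equation}\label{eq:whitney}
|Q|=1\qquad\text{or}\qquad|Q|\le\Lambda_F(s)/2\ \text{ for all }s\in Q .
\end{equation}
The fork has two \emph{branches} $\sigma=\pm1$, and each branch contains one
block for every piece. The velocity of this block is $v+\sigma e_k$ in the left
half and $v-\sigma e_k$ in the right half.

A leaf $P$ of height $s$ is placed at the point
\begin{equation}\label{eq:position}
x(P)=\sum_{F\ni P}\sigma_F\,\Lambda_F(s)\,e_{k_F}.
\end{equation}
The sum is over the forks containing $P$, where $k_F$ is the order of $F$ and
$\sigma_F$ is the branch of $F$ that contains $P$. On the interval of any
block, the terms that come from its proper ancestors add up to an affine
function of $s$ whose slope is the velocity of the block. Let $M$ be the set of
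all the points $x(P)$. On the line they are integers of absolute value at most
$2^L$. In general there are at most $2^L$ leaves of each height, so
$|M|\le4^L$.

\paragraph{Clocks}
A block of order $k$ has a clock $\tau$ that runs from $0$ to $B_k$. In a plain
block the leaves are \emph{current} from left to right, each for $r_k$ units of
the clock. In a branch $\sigma$ of a fork the blocks are run from left to
right, and the current one is the first unfinished one. The branch clock
$\tau^\sigma$ is the sum of their clocks. It runs from $0$ to $B_k'$, the sum
of $B_{k'}$ over the orders $k'$ of the pieces.

Weighted by length, the average of $k-k'$ over the pieces is at most
$\sum_{i\ge0}(3+i)2^{-i-1}=4$. Also $0\le r_k-r_{k'}\le8(k-k')r_k/k$. Hence
$0\le B_k-B_k'\le32B_k/k$. Put $m=\lfloor k/512\rfloor$ and $h=B_k/(4m^2)$.
Since $k/1024\le m\le k/512$,
\begin{equation}\label{eq:race}
0\le B_k-B_k'\le hm/4,\qquad hm\le256B_k/k,\qquad h\le2^{k-7}.
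\end{equation}

The clock $\tau$ of a fork drives its branch clocks in three phases. Every fork
has its own independent fair coins.
\begin{enumerate}
\item \emph{Opening.} While $\tau\le B_k/4$, we set $\tau^+=\tau^-=\tau$.
\item \emph{Race.} This phase consists of rounds. Let $Z$ be the sum of the
coins of the earlier rounds. As soon as $\tau$ reaches the start of a round, a
coin $\xi=\pm1$ is tossed. During the round $\tau$ increases by
$\frac h2(1-\xi Z/m)$, the clock $\tau^\xi$ increases by $h$ linearly in
$\tau$, and the other branch clock stands still. The race ends when $|Z|=m$, or
after $m^2$ rounds. The branch with the larger clock is then killed, a tie
being broken by one more coin.
\item \emph{Closing.} The clock of the surviving branch increases linearly in
$\tau$, and reaches $B_k'$ when $\tau=B_k$.
\end{enumerate}

\begin{lemma}\label{lem:race}
The race takes place while $B_k/4\le\tau\le B_k/2$. As long as the branch
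$\sigma$ has not been killed, $|\tau^\sigma-\tau|\le hm$. In the closing phase
$\tau^\sigma-\tau$ is non-decreasing.
\end{lemma}
\begin{proof}
A round increases $\tau$ by a positive amount smaller than $h$, and
$m^2h=B_k/4$. By induction, after $j$ rounds
\[
\tau^+-\tau^-=hZ,\qquad\tau=\frac{\tau^++\tau^-}2+h\,\frac{j-Z^2}{4m}.
\]
This gives the bound $hm$ at the ends of rounds, and by linearity in between.
At the end of the race $|Z|=m$ or $j=m^2$. In both cases the survivor has
\[
\tau-\tau^\sigma=h\Bigl(\frac{|Z|}2+\frac{j-Z^2}{4m}\Bigr)\ge\frac{hm}4\ge B_k-B_k' .
\]
In the closing phase $\tau-\tau^\sigma$ moves linearly from this value to
$B_k-B_k'$.
\end{proof}

\paragraph{Tasks}
The clock $t\in[0,B_L]$ of the root serves as time, and it drives all the other
clocks. A leaf is \emph{alive} if it is current and is reached from the root
through current blocks and branches that have not been killed. Let
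$0=t_0<t_1<\dots<t_N=B_L$ be the times at which some leaf, phase, or round
begins or ends. Their number is bounded. During \emph{step} $j$, which is the
interval $(t_{j-1},t_j)$, the set of alive leaves is fixed. The cost of an alive
leaf in this step is the increase of the clock of its plain block.

Task $j$ charges a point of $M$ the least cost of an alive leaf placed there.
If there is no such leaf, it charges $B_L+2\diam M$. The first $j$ tasks are
determined by the coins tossed up to time $t_{j-1}$.

\subsection{Proof of Theorem~\ref{thm:lower}}

We first show that the alive leaves of a block have nearly the same height.
This is what keeps the two branches of a fork apart. Let $\delta=400/k_0$.

\begin{lemma}\label{lem:height}
Let a leaf of height $s$ be alive in some step, and let it lie in a block with
interval $[s_0,s_0+2^k]$ and clock $\tau$. Throughout the step, including its
endpoints,
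\[
|s-s_0-\tau/r_k|\le\delta2^k+1 .
\]
\end{lemma}
\begin{proof}
This is clear for a plain block. For a fork, let $\bar s$ be the piecewise
linear function on $[0,B_k']$ that maps the range of the branch clock spent in
each piece onto that piece. If the leaf lies in the branch $\sigma$ and the
piece $Q$, then by induction
\begin{equation}\label{eq:sbar}
|s-\bar s(\tau^\sigma)|\le\delta|Q|+1 .
\end{equation}
As a function of $\tau^\sigma$, the quantity
$r_k(\bar s(\tau^\sigma)-s_0)-\tau^\sigma$ increases from $0$ to $B_k-B_k'$. By
Lemma~\ref{lem:race} and~\eqref{eq:race},
\[
|\bar s(\tau^\sigma)-s_0-\tau/r_k|\le\tfrac54hm/r_k\le320\cdot2^k/k_0 .
\]
Since $|Q|\le2^k/8$ and $\delta/8+320/k_0\le\delta$, the lemma follows.
\end{proof}

We next define a potential. A round is \emph{in progress} from the toss of its
coin until it ends. Let $\psi_t(F,\sigma)$ be the amount by which
$\tau^\sigma-\tau$ is due to change in the rest of the round of $F$ in progress
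at time $t$. If no round is in progress, it is $0$. We have
$|\psi_t(F,\sigma)|\le h$ and $|\psi_t(F,+)-\psi_t(F,-)|\le h$. For a leaf $P$
let
\[
\Psi_t(P)=\sum_{F\ni P}\psi_t(F,\sigma_F),
\]
and let $\Psi_t^-(P)$ be the same quantity just before the tosses at time $t$.
A fork that reaches the start of a round tosses its coin even if an ancestor
kills it at that moment.

\begin{lemma}\label{lem:switch}
If $P$ is alive in step $j$ and $P'$ is alive in step $j+1$, then
\[
|\Psi_{t_j}(P)-\Psi_{t_j}(P')|\le\|x(P)-x(P')\|.
\]
\end{lemma}
\begin{proof}
Suppose first that no fork has $P$ and $P'$ in different branches. Then at time
$t_j$ each fork that contains only $P$ has just finished, and each fork that
contains only $P'$ has clock $0$. None of them has a round in progress, and the
left-hand side is zero.

Otherwise let $F$ be the fork that separates them, with order $k$, velocity
$v$, and clock $\tau$ at time $t_j$. Let $s,s'$ be the heights of the leaves,
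let $Q,Q'$ be their pieces in $F$, and let $\Sigma=\Lambda_F(s)+\Lambda_F(s')$.
Neither branch of $F$ was killed before step $j$, so $\tau\le B_k/2$. If
$\tau\ge B_k/4$, then Lemma~\ref{lem:height} gives $\Sigma\ge2^k/4$ and
$|s-s'|\le2\delta2^k+2$. If $\tau<B_k/4$, then the branch clocks are equal,
and~\eqref{eq:sbar} gives $|s-s'|\le\delta(|Q|+|Q'|)+2$. In both cases,
using~\eqref{eq:whitney} in the second,
\begin{equation}\label{eq:shear}
|s-s'|\le8\delta\Sigma+4 .
\end{equation}

The forks below $F$ that contain $P$ have distinct orders.
By~\eqref{eq:whitney} their total length is at most $\Lambda_F(s)$, and
likewise for $P'$. By~\eqref{eq:race} these forks contribute at most
$2^{-7}\Sigma$ to the difference of potentials. The fork $F$ contributes only
if $\tau\ge B_k/4$, and then at most $2^{k-7}\le2^{-5}\Sigma$. The ancestors of
$F$ contribute nothing. So the left-hand side is at most $\Sigma/4$.

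We may assume that it is not zero. Then either $\tau\ge B_k/4$, or one of the
leaves lies in a fork below $F$. Either way $\Sigma\ge2^{k_0-2}$. Since
$\delta V\to0$ and $V2^{-k_0}\to0$ as $L\to\infty$,
inequality~\eqref{eq:shear} yields $V|s-s'|\le\Sigma/4$.

Now consider $x(P)-x(P')$. In~\eqref{eq:position} the fork $F$ contributes
$\pm\Sigma e_k$. Its ancestors contribute $v(s-s')$, and $\|v\|\le V$ because
$F$ is not plain. Each fork below $F$ contributes at most half its length in
norm. Hence
\[
\|x(P)-x(P')\|\ge\Sigma-\Sigma/4-\Sigma/2=\Sigma/4 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:online}
From any initial state, every deterministic online algorithm pays at least
$B_L$ in expectation.
\end{lemma}
\begin{proof}
The charge at a point with no alive leaf exceeds the cost of a detour to an
alive leaf. So we may assume that the algorithm serves task $j$ at an alive
leaf $P_j$ and pays the cost of that leaf. The leaf $P_j$ is determined by the
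coins tossed up to time $t_{j-1}$.

The cost of $P_j$ in step $j$ equals $t_j-t_{j-1}$ plus the increase of
$\tau^{\sigma_F}-\tau$, summed over the forks $F\ni P_j$. For a given fork this
increase is zero in the opening and non-negative in the closing. In the race it
equals the decrease of $\psi$. The cost is therefore at least
\[
t_j-t_{j-1}+\Psi_{t_{j-1}}(P_j)-\Psi^-_{t_j}(P_j).
\]
As $\Psi_{t_0}(P_1)=\Psi^-_{t_N}(P_N)=0$, the total service cost is at least
\[
B_L+\sum_{j=1}^{N-1}\bigl(\Psi_{t_j}(P_{j+1})-\Psi_{t_j}(P_j)\bigr)+\sum_{j=1}^{N-1}\bigl(\Psi_{t_j}(P_j)-\Psi^-_{t_j}(P_j)\bigr).
\]
By Lemma~\ref{lem:switch}, the first sum plus the movement cost is
non-negative. The $j$th term of the second sum is the sum of
$\frac h2\xi(\sigma_F+Z/m)$ over the forks $F\ni P_j$ that start a round at time
$t_j$. Everything in this expression except the fresh coins $\xi$ is determined
by the earlier coins. So the second sum has expectation zero.
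\end{proof}

\begin{lemma}\label{lem:offline}
Let $\varsigma=\sqrt L$ on the line and $\varsigma=L^{1/p}$ in $\ell_p$. There
is an offline solution that starts and ends at $0$ and has expected cost at
most $(\varsigma+2)2^L$.
\end{lemma}
\begin{proof}
In every fork, follow the branch that is going to survive. This solution is
always at an alive leaf, and it visits one leaf of each height
$s=0,\dots,2^L-1$. Suppose that the leaf of height $s$ lies in a plain block of
order $k$ and velocity $v$. The service cost paid there is at most $r_k$. Each
$\Lambda_F$ vanishes at the ends of its interval, so the move to the next leaf,
or back to $0$ after the last leaf, costs $\|v\|$.

Fix $s$. The survivor of a fork depends only on its own coins, and by symmetry
it is uniform. So $v$ is a sum of at most $L$ terms $\pm e_i$, with distinct
indices and independent uniform signs, stopped if its norm exceeds $V$. In
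$\ell_p$ we get $\|v\|\le L^{1/p}\le V$. On the line $\E v^2\le L$, and by
Hoeffding's inequality $\Pr[|v|>V]\le2L\exp(-L^{1/3}/2)\le L^{-2}$. In both
cases $\E\|v\|\le\varsigma$ and $\E r_k\le r_{k_0}+r_LL^{-2}\le2$.
\end{proof}

\emph{Proof of Theorem~\ref{thm:lower}.} Concatenate arbitrarily many
independent copies of the task sequence. Lemma~\ref{lem:online} applies to each
copy, and so it bounds the expected cost of randomized algorithms as well.
Together with Lemma~\ref{lem:offline} this gives
$\rho(M)\ge\varepsilon L^2/(\varsigma+2)$. \qed

\section{Applications}\label{sec:app}

\subsection{The Line, Trees, and Euclidean Space}

CAT(0) spaces are $(2,1)$-convex, and $n$ equally spaced points contain a copy
of the space in the first part of Theorem~\ref{thm:lower} with
$L=\lfloor\log_2n\rfloor-2$. Combining this with Theorem~\ref{thm:upper}, we
obtain

\begin{theorem}\label{thm:line}
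The randomized competitive ratio of the MTS on $n$ equally spaced points on the
line is $\Theta(\log^{3/2}n)$. Every $n$-point subset of a CAT(0) space, and in
particular every $n$-point tree metric or Euclidean metric, has competitive
ratio $O(\log^{3/2}n)$.
\end{theorem}

Cycles, and grids of any fixed dimension, contain $n^{\Omega(1)}$ equally spaced
points of a line and embed in Euclidean space with constant distortion. Their
ratio is therefore also $\Theta(\log^{3/2}n)$. Any metric space with Euclidean
distortion $D$ has ratio $O(D\log^{3/2}n)$.

\subsection{Subsets of $\ell_q$}

For $q\ge2$ we apply Observation~\ref{obs:examples}, Theorem~\ref{thm:upper},
and the second part of Theorem~\ref{thm:lower}. For $q\le2$ the lower bound
comes from the line instead.

\begin{theorem}\label{thm:lq}
The worst randomized competitive ratio of an $n$-point subset of $\ell_q$ is
$\Theta(\log^{2-1/q}n)$ for $2\le q<\infty$, with absolute constants. For each
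fixed $1<q\le2$ it is $\Theta(\log^{3/2}n)$.
\end{theorem}

Every $n$-point metric space embeds isometrically in $\ell_\infty^n$, and hence
with distortion at most $e$ in $\ell_q$ for $q\ge\ln n$. So
Theorem~\ref{thm:lq} contains the $\Theta(\log^2n)$ bound for general metric
spaces~\cite{BCLL21,BCR23}.

\subsection{$k$ Servers on the Line}

With $k$ servers on $k+1$ points, a configuration is determined by the one
uncovered point, called the \emph{hole}. The problem is then a special case of
the MTS on the same points. A reduction in the opposite direction is given by
Bartal, Bollob\'as, and Mendel~\cite{BBM06}. On the line it takes the following
simple form.

Let $n=\lfloor(k+1)/2\rfloor$. Split $\{1,\dots,k+1\}$ into $n$ consecutive
groups of size two, except that the last may have size three. The $x$th group
represents the state $x$ of the MTS on $\{1,\dots,n\}$. Present the tasks in
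continuous time. Whenever the cost accumulated at $x$ reaches a new integer,
request a point of group $x$, going through the group cyclically.

Take a $k$-server algorithm. We may assume that it is lazy, so that it pays the
distance travelled by the hole. Let the MTS algorithm follow the group of the
hole, and serve each task at the cheapest state visited during that task.
Between two moves of the hole its group accumulates a cost of at most $3$. The
MTS algorithm thus pays at most $4$ times the cost of the servers, plus $3$.

Conversely, given an offline MTS solution, keep the hole in the group of its
state. A visit with service cost $s$ sees at most $s+1$ requests to that group,
and each costs at most $2$ to avoid. A move from $x$ to $y$ costs at most
$2|x-y|+2$. So the offline cost grows by at most a constant factor and an
additive constant. Theorem~\ref{thm:line} now gives

\begin{theorem}
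The randomized competitive ratio of the $k$-server problem on $k+1$ equally
spaced points is $\Theta(\log^{3/2}k)$. Consequently, on the real line it is
$\Omega(\log^{3/2}k)$.
\end{theorem}

\section{Concluding Remarks}

Theorems~\ref{thm:line} and~\ref{thm:lq} give the worst case within each class
of spaces, and the exact order for paths, cycles, and grids of fixed dimension.
They do not give the ratio of each individual space. Even a subset of the line
may be close to an HST, and then its ratio is $\Theta(\log n)$. It would be
interesting to find a geometric parameter that determines $\rho(M)$ up to a
constant factor. We have also made no attempt to bound the running time of our
algorithm.

For $k$ servers on the whole line, a gap remains between our
$\Omega(\log^{3/2}k)$ and the $O(\log^2k)$ announced in~\cite{OAI26}. Our upper
bound follows a single moving point, and we do not know whether clocks can be
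used for many servers at once.

\end{document}
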